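\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\co}{\colon\thinspace}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem*{question}{Question}

\title[$C^0$--rigidity of the reduction]{Coisotropic reduction and $C^0$--symplectic rigidity}
\author{Claude}
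\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Humili\`ere, Leclercq and Seyfaddini showed that a symplectic homeomorphism which
takes a coisotropic submanifold to a smooth submanifold respects the characteristic
foliations, and hence induces a homeomorphism of the reductions. We prove that the
induced map is symplectic in a stable sense: over a contractible compact set, it is a
uniform limit of projections of symplectic embeddings defined on products with
arbitrarily large balls. This proves the non-squeezing conjecture of Buhovsky and
Opshtein in every dimension and codimension. It also shows that the induced map
always preserves a normalized capacity, which answers a question of Opshtein.
The proof closes up the characteristic leaves into tori.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

The restriction of a symplectic form to a coisotropic submanifold $C$ contains two
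pieces of information. Its kernel defines the characteristic foliation, and
transversally to this foliation it is a symplectic form. When the leaves are the
fibers of a submersion from $C$ onto a manifold $\cR$, as is always the case locally,
this form descends to $\cR$, which is called the reduction of $C$. The foliation is
known to be $C^0$--rigid. The purpose of this paper is to establish the
$C^0$--rigidity of the transverse symplectic structure.

Our starting point is the following theorem of Humili\`ere, Leclercq and Seyfaddini
\cite[Theorem 1]{HLS15}: \emph{if a symplectic homeomorphism takes a coisotropic
submanifold $C$ to a smooth submanifold $C'$, then $C'$ is coisotropic, and the
leaves of $C$ are sent to the leaves of $C'$.} It was preceded by results of
Laudenbach--Sikorav \cite{LS} on Lagrangians and of Opshtein \cite{Op09} on
hypersurfaces.

Throughout the introduction, $C$ is a coisotropic submanifold of codimension $k$,
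$\theta$ is a symplectic homeomorphism defined near $C$, and $C'=\theta(C)$ is smooth.
We suppose that $C$ and $C'$ have reductions $\cR$ and $\cR'$, of dimension $2m>0$.
By the above theorem, $\theta$ induces a homeomorphism
\[ f\co \cR\to\cR'. \]
The smooth approximations of $\theta$ need not send $C$ to $C'$, so they do not
induce approximations of $f$. Our main result produces such approximations after
stabilization. We say that a compact set $K\subset\cR$ is \emph{contractible in
$\cR$} if it has a neighborhood whose inclusion in $\cR$ is null-homotopic. We write
$B^{2n}(a)$ for the open ball of capacity $a$, and
$Z^{2n}(a)=B^2(a)\times\R^{2n-2}$.

\begin{theo}\label{theo:main}
Set $N=4m+k+7$. For every compact set $K$ which is contractible in $\cR$, there are a
neighborhood $O$ of $K$ and smooth symplectic embeddings
\[ \Phi_j\co O\times B^{2N}(j)\longrightarrow \cR'\times\R^{2N},\qquad j\geq 1, \]
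such that, $\pr$ being the projection to $\cR'$,
\[ \sup_{(z,w)\in O\times B^{2N}(j)}\dist\big(\pr\,\Phi_j(z,w),f(z)\big)
   \longrightarrow 0 \quad\text{as } j\to\infty. \]
\end{theo}

There is no assumption on the leaves, which may be small discs, nor on the domain of
$\theta$, which may be a very thin neighborhood of $C$. Nevertheless $K$ can be large,
and the balls exhaust $\R^{2N}$. Consequently, embedding obstructions for contractible
domains apply to $f$ as soon as they persist under products with large balls. Here is
the first example.

\begin{corol}\label{cor:nonsqueezing}
Let $B\subset\cR$ be symplectomorphic to $B^{2m}(a)$. If $f(B)$ embeds symplectically
in $Z^{2m}(A)$, then $a\leq A$.
\end{corol}

This was conjectured by Buhovsky and Opshtein \cite[Conjecture 1]{BO}; see also
\cite[Conjecture 1]{Op22}. Opshtein has also asked whether $f$ always preserves a
capacity; see the introduction of \cite{HLS16}. To answer this, let $w$ be the Gromov
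width and define the \emph{stable width} of a symplectic manifold $W$ by
\[ w_\infty(W)=\sup_{\ell\geq0}\,w(W\times\R^{2\ell}). \]
It is monotone and conformal, and Gromov's non-squeezing theorem \cite{Gr} gives
$w_\infty(B^{2m}(a))=w_\infty(Z^{2m}(a))=a$. Thus it is a normalized capacity.

\begin{corol}\label{cor:width}
For every open set $W\subset\cR$, we have $w_\infty(f(W))=w_\infty(W)$. If the
inclusion of $W$ in $\cR$ is null-homotopic, then moreover every relatively compact
open subset of $W\times\R^{2N}$ embeds symplectically in $f(W)\times\R^{2N}$, and vice
versa.
\end{corol}

Several cases of these two problems were known. If $f$ is smooth, then it is
symplectic \cite{BO,HLS16}. Buhovsky and Opshtein \cite{BO} proved
Corollary~\ref{cor:nonsqueezing} for hypersurfaces. Humili\`ere, Leclercq and
Seyfaddini \cite{HLS16} considered a homeomorphism $\theta$ of a whole standard torus
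which preserves a standard coisotropic subtorus. They showed that $f$ then preserves
the spectral capacity, an invariant which we do not treat here. The closest results
to ours are those of Opshtein \cite{Op22}, who obtained
Corollary~\ref{cor:nonsqueezing} in three situations: when $C$ and $C'$ are products
whose leaf is a closed manifold of non-positive curvature; when $m=1$; and, in a local
model, when $a$ is smaller than a constant depending on $\theta$. A version of
Corollary~\ref{cor:nonsqueezing} for polydiscs had been announced in the preprint
\cite{BO2}. It is not listed among the known results in \cite{Op22}, and we do not use
it.

We do not prove that $f$ is itself a symplectic homeomorphism, so the following
problem from \cite{HLS16} is solved only up to stabilization.

\begin{question}
Can one take $N=0$ in Theorem \ref{theo:main}?
\end{question}

The proof of Theorem \ref{theo:main} goes through a dynamical statement, which needs
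no topological hypothesis. It says that $f$ transports smooth Hamiltonian flows on
$\cR$ to reductions of continuous Hamiltonian flows, in the sense of M\"uller and Oh
\cite{MO}, with the expected generators. We identify a torus $\T^\ell$ with the zero
section of $T^*\T^\ell$.

\begin{theo}\label{theo:dynamics}
For every $H\in C^\infty_c([0,1]\times\cR)$ there is a continuous Hamiltonian
$G\in C^0_{\Ham}(\cR'\times T^*\T^{k+6})$ with the following properties. For all $t$
and all $z\in\cR$, the function $G_t$ equals $H_t(z)$ on $\{f(z)\}\times\T^{k+6}$, and
$\phi_G^t$ maps this torus onto $\{f(\phi_H^t(z))\}\times\T^{k+6}$.
\end{theo}

This yields a second invariant. For a compact set $A\subset\cR$, let $e_\ell(A)$ be
the displacement energy of $A\times\T^\ell$ in $\cR\times T^*\T^\ell$, and set
$e_\infty(A)=\inf_{\ell\geq1}e_\ell(A)\in[0,\infty]$.

\begin{corol}\label{cor:energy}
For every compact set $A\subset\cR$, we have $e_\infty(f(A))=e_\infty(A)$.
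\end{corol}

For hypersurfaces, the invariance of a stable displacement energy goes back to
\cite{BO}; see the introduction of \cite{Op22}.

\subsection*{Main tools: furling and fragmentation}

Suppose that the leaves are tori. A neighborhood of the zero section of $T^*\T^N$,
however thin, contains arbitrarily large symplectic balls in its universal cover.
Theorem~\ref{theo:main} then follows by lifting approximations of $\theta$ to this
cover. This argument is due to Opshtein \cite[Section 2]{Op22}. Our contribution is to
show that one can always arrive at this situation, by replacing $\theta$ with another
symplectic homeomorphism which induces the same map $f$.

Near a point of $\cR$ we do this by \emph{furling}. This is a variant of Kirby's torus
trick \cite{Ki}, due to R.~D.~Edwards, from the deformation theory of homeomorphisms;
see \cite{EK,Si}. It makes an embedding periodic by composing conjugates of the
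embedding and of its inverse. One of the conjugating maps compresses an interval,
which a symplectic map cannot do in all directions. Along the leaves, however, it can
be done by a cotangent lift, and the resulting composition induces
$f\circ f^{-1}\circ f=f$ on the reduction. Before furling, we bring $\theta$ close to
the identity along the leaves by raising their dimension and applying smoothing
theory. This preparation already appears in \cite[Section 4]{BO2}.

The local models are not glued to each other. Instead, Banyaga's fragmentation lemma
\cite{Ba} turns them into Theorem~\ref{theo:dynamics}. After adding variables, a
Hamiltonian isotopy pushes $K$ over a single point of $\cR$, and the lift of this
isotopy spreads the local model at that point over all of $K$.

Apart from the theorem of \cite{HLS15}, which defines $f$, the only rigidity result we
use is Gromov's theorem, and it is needed only for Corollary~\ref{cor:nonsqueezing}
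and for the normalization of $w_\infty$.

\subsection*{Organization of the paper}

Section \ref{sec:prelim} contains the definitions and the result from smoothing theory
that we need. Furling is carried out in Section~\ref{sec:furling}.
In Section~\ref{sec:dynamics} we prove Theorem~\ref{theo:dynamics} and
Corollary~\ref{cor:energy}. In Section~\ref{sec:rigidity} we prove
Theorem~\ref{theo:main} and Corollaries~\ref{cor:nonsqueezing} and~\ref{cor:width}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic homeomorphisms and continuous Hamiltonians}\label{sec:sympeo}

We use the definition of \cite{BO}, which includes the homeomorphisms of \cite{HLS15}.

\begin{definition}
A homeomorphism $\theta\co U\to V$ between open subsets of symplectic manifolds $M$
and $M'$ is symplectic if, on every open set $U'\Subset U$, it is the uniform limit of
smooth symplectic embeddings $\theta_j\co U'\to M'$.
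\end{definition}

In this situation, every compact subset of $\theta(U')$ lies in $\theta_j(U')$ for
large $j$, and $\theta_j^{-1}\to\theta^{-1}$ uniformly on it. Restrictions, inverses
and compositions of symplectic homeomorphisms are symplectic. For these facts, see
\cite[Proposition 1.5]{BO} and its proof. Products of symplectic homeomorphisms are
clearly symplectic.

A continuous function $G$ on $[0,1]\times M$ belongs to $C^0_{\Ham}(M)$ if it is the
uniform limit of smooth Hamiltonians, supported in a fixed compact set, whose flows
converge uniformly to an isotopy of homeomorphisms $\phi^t_G$. If $G$ and $G'$ are in
$C^0_{\Ham}(M)$, then so is
\[ (G\# G')_t=G_t+G'_t\circ(\phi_G^t)^{-1}, \]
and it generates $\phi_G^t\phi_{G'}^t$; see \cite{MO} or \cite[Section 2.1]{HLS15}.
If $\theta\co U\to V$ is a symplectic homeomorphism and
$H\in C_c^\infty([0,1]\times U)$, then $H\circ\theta^{-1}$, extended by zero, is in
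$C^0_{\Ham}(M')$. It generates $\theta\phi_H^t\theta^{-1}$, extended by the identity.
This is seen by using the approximations $H\circ\theta_j^{-1}$.

\subsection{Lifts and reduced homeomorphisms}\label{sec:lifts}

It will be convenient to take $\T=\R/4\Z$. Let $Q=\T^i\times\R^{k-i}$. We write $(q,p)$
for points of $T^*Q$, and view $\cR\times Q$ as the subset $\{p=0\}$ of
$\cR\times T^*Q$. From now on, $f\co\cR\to\cR'$ is a homeomorphism between arbitrary
symplectic manifolds of dimension $2m$.

\begin{definition}
Let $E\subset\cR\times Q$. A lift of $f$ near $E$ is a symplectic homeomorphism
$\Theta$, from a neighborhood of $E$ in $\cR\times T^*Q$ onto an open subset of
$\cR'\times T^*Q$, such that
\begin{equation}\label{eq:lift}
\Theta(z,q,0)=\big(f(z),\,q+u(z,q),\,0\big)
\end{equation}
at all points $(z,q,0)$ of its domain. Here $u$ is a continuous $\R^k$--valued
function, called the drift. A toral lift of rank $k$ over $K\subset\cR$ is a lift near
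$K\times\T^k$.
\end{definition}

By invariance of domain, the points \eqref{eq:lift} form an open subset of
$\cR'\times Q$. Its complement in $\cR'\times Q$ is closed, and we always remove the
preimage of this complement from the domain of $\Theta$. Then $\Theta^{-1}$ is a lift
of $f^{-1}$, with drift $-u\circ\Theta^{-1}$. A composition of lifts is a lift of the
composition, and the drifts add up. A toral lift over $K$ maps $\{z\}\times\T^k$
\emph{onto} $\{f(z)\}\times\T^k$ for each $z\in K$, since the image is open and closed
in this torus.

\begin{definition}
The homeomorphism $f$ is reduced, of corank $k$, if for every $z\in\cR$ it has a lift
near the point $(z,0)\in\cR\times\R^k$.
\end{definition}

If $f$ is reduced of corank $k$, then so are $f^{-1}$, the restriction $W\to f(W)$ to
any open set, and $f\times\Id_P$ for any symplectic manifold $P$. Multiplying the
lifts by the identity of $T^*\R$ shows that $f$ is also reduced of corank $k+1$.

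\begin{lemma}\label{lem:is-reduced}
The homeomorphism $f$ of Section \ref{sec:intro} is reduced of corank $k$.
\end{lemma}

\begin{proof}
Let $\pi\co C\to\cR$ and $\pi'\co C'\to\cR'$ be the projections, so that
$\pi'\theta=f\pi$ on $C$, and let $z=\pi(x)$. There is a Darboux chart centered at $x$
in which $C$ is $\R^{2m}\times\R^k\subset\R^{2m}\times T^*\R^k$; see
\cite[Section 5]{HLS15}. Near $x$, the map $\pi$ is the projection to $\R^{2m}$
followed by a local symplectomorphism to $\cR$. We thus get a symplectic chart with
values in $\cR\times T^*\R^k$, in which $C$ is $\cR\times\R^k$ and $\pi$ is the first
projection. Choose such a chart at $\theta(x)$ too. In these charts, $\theta$
satisfies \eqref{eq:lift}.
\end{proof}

\emph{We will prove all the statements of the introduction for an arbitrary reduced
homeomorphism of corank $k$.}

\begin{remark}
Being reduced is a local property. Our results therefore hold if $\theta$ is only
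locally a limit of symplectic embeddings, including when $k=0$ and $f=\theta$. When the
leaf space of $C$ is not a manifold, they apply to the restriction of $\theta$ to any
topological transversal of the foliation, the transversal and its image being given
the symplectic structures of the local leaf spaces. They also apply to the transverse
changes of charts of the $C^0$--coisotropic submanifolds of \cite[Section 6]{HLS15}.
\end{remark}

\subsection{Two topological facts}

\begin{theo}[Kirby--Siebenmann]\label{theo:KS}
Let $g\co Y\to X$ be a homeomorphism between contractible open subsets of $\R^k$, with
$k\geq6$. For every $\eps>0$ there is a diffeomorphism $\gamma\co Y\to X$ such that
$|\gamma-g|<\eps$ on $Y$.
\end{theo}

Indeed, $X$ being contractible, its standard smooth structure is concordant to the one
transported by $g$, by the classification theorem \cite[Essay IV, Theorem 10.1]{KS}.
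Concordant structures are $\eps$--isotopic \cite[Essay I, Theorem 4.1]{KS}.

\begin{lemma}\label{lem:injective}
Let $h\co X\to Y$ be a local homeomorphism between manifolds which is injective on a
compact set $E$. Then $h$ is injective on an open neighborhood $X_0$ of $E$.

Suppose moreover that $h_j\to h$ uniformly, and that each point of $X$ has a
neighborhood on which $h_j$ is injective for all large $j$. Then, for every
$X_1\Subset X_0$, the map $h_j$ is injective on $X_1$ for all large $j$.
\end{lemma}

\begin{proof}
If the first claim fails, there are points $x_j\neq y_j$ with $h(x_j)=h(y_j)$ which
converge to points $x,y\in E$. Then $h(x)=h(y)$, so $x=y$, and this contradicts local
injectivity. If the second claim fails, then along a subsequence there are points
$x_j\neq y_j$ with $h_j(x_j)=h_j(y_j)$ which converge to $x,y\in X_0$. Again $x=y$,
and this contradicts the assumption on the $h_j$ near $x$.
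\end{proof}

\section{Furling the characteristic leaves}\label{sec:furling}

The goal of this section is the following local result.

\begin{prop}\label{prop:local}
Let $f$ be reduced of corank $k\geq6$. Every point of $\cR$ has a compact neighborhood
over which $f$ has a toral lift of rank $k$.
\end{prop}

\subsection{Furling one coordinate}

Fix a compact set $K\subset\cR$. For $0\leq i\leq k$, put
\[ Q_i=\T^i\times\R^{k-i},\qquad D_i(a)=\T^i\times[-a,a]^{k-i}. \]
We call $q_{i+1},\dots,q_k$ the \emph{free} coordinates of $Q_i$. A lift near
$K\times D_i(a)$ is \emph{$\eta$--small} if, on $K\times D_i(a)$, it changes each free
coordinate by at most $\eta$.

\begin{lemma}\label{lem:furl}
Let $0\leq i<k$, $a\geq7$ and $0<\eta\leq\frac1{10}$. If $f$ has an $\eta$--small lift
near $K\times D_i(a)$, then it has a $3\eta$--small lift near $K\times D_{i+1}(a-1)$.
\end{lemma}

\begin{proof}
Let $h$ be the given lift and $u$ its drift.

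\medskip\noindent\emph{Step 1: the inverse of $h$.}
For $z\in K$, the map $g_z(q)=q+u(z,q)$ is continuous and injective on $D_i(a)$, hence
open on its interior. It sends the boundary of $D_i(a)$ outside $D_i(a-2\eta)$.
Therefore $g_z(D_i(a))\cap D_i(a-2\eta)$ is open and closed in the connected set
$D_i(a-2\eta)$. It contains $g_z(0)$, so
\[ f(K)\times D_i(a-2\eta)\subset h\big(K\times D_i(a)\big). \]
It follows that $h^{-1}$ is an $\eta$--small lift of $f^{-1}$ near
$f(K)\times D_i(a-2\eta)$.

\medskip\noindent\emph{Step 2: the furling formula.}
In this proof we write $t=q_{i+1}$. Let $\tau(t)=t+4$, and let $\sigma$ be an
increasing diffeomorphism of $\R$ such that
\[ \sigma(t)=t+4\ \text{ for } t\leq-4,\qquad \sigma(t)=t\ \text{ for } t\geq1. \]
In particular $\sigma^{-1}=\tau^{-1}$ on $\{t\leq0\}$. We use the same letters for the
cotangent lifts of these maps, acting on $\cR\times T^*Q_i$ and on
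$\cR'\times T^*Q_i$. They are smooth lifts of the identity which affect only $t$ and
its dual coordinate. Define
\begin{equation}\label{eq:furl}
h'=(\tau h\tau^{-1})\circ(\sigma h^{-1}\sigma^{-1})\circ h .
\end{equation}
For an interval $I$, let
\[ E(I)=K\times\T^i\times I\times[-a+1,a-1]^{k-i-1}\subset\cR\times Q_i. \]
Starting from a point of $E([-2,3])$ and applying the factors of \eqref{eq:furl} in
turn, we find that $t$ lies in the following intervals:
\[
\begin{array}{ll}
\text{after } h: & [-2-\eta,\ 3+\eta],\\
\text{after } \sigma^{-1}: & [-6-\eta,\ 3+\eta],\\
\text{after } h^{-1}: & [-6-2\eta,\ 3+2\eta],\\
\text{after } \sigma: & [-2-2\eta,\ 3+2\eta],\\
\text{after } \tau^{-1}: & [-6-2\eta,\ -1+2\eta].
\end{array}
\]
Each factor $h^{\pm1}$ changes the other free coordinates by at most $\eta$. Since
$a\geq7$ and $3\eta\leq1$, the map $h^{-1}$ is evaluated in $f(K)\times D_i(a-2\eta)$,
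and both copies of $h$ are evaluated in $K\times D_i(a)$. Hence $h'$ is defined near
$E([-2,3])$, and it is a lift of $f\circ f^{-1}\circ f=f$. On $E([-2,3])$ it changes
$q_{i+2},\dots,q_k$ by at most $3\eta$. As $\sigma$ is increasing, the same
computation gives, for $x\in E([-2,3])$,
\begin{equation}\label{eq:bounds}
\begin{aligned}
t(x)\leq2\ &\Longrightarrow\ t(h'(x))\leq2+3\eta,\\
t(x)\geq-1\ &\Longrightarrow\ t(h'(x))\geq-1-3\eta.
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 3: periodicity.}
For $x$ near $E([-2,-1])$ we have
\begin{equation}\label{eq:left}
t(h(x))<0\quad\text{and}\quad t(h^{-1}\tau^{-1}h(x))<-4 .
\end{equation}
So $\sigma^{\pm1}$ may be replaced by $\tau^{\pm1}$ in \eqref{eq:furl}, the two
bracketed factors cancel, and $h'(x)=h(x)$. For $x$ near $E([2,3])$ we have
\begin{equation}\label{eq:right}
t(h(x))>1\quad\text{and}\quad t(x)>1 .
\end{equation}
So $\sigma^{\pm1}$ may be replaced by the identity, and $h'(x)=\tau h\tau^{-1}(x)$.
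It follows that
\begin{equation}\label{eq:periodic}
h'\tau=\tau h'\quad\text{near } E([-2,-1]).
\end{equation}
The same cancellations show that the drift of $h'$ is $u$ near $E([-2,-1])$ and
$u\circ\tau^{-1}$ near $E([2,3])$.

Let $U'$ be an open neighborhood of $K\times D_i(a)$, relatively compact in the domain
of $h$. In the space of all the variables other than $t$, including $p$, choose a
relatively compact open neighborhood $P$ of
$K\times\T^i\times[-a+1,a-1]^{k-i-1}\times\{p=0\}$. We take it so small that:
\begin{itemize}
\item $h'$ is defined on $\overline P\times[-2,3]$, and computing it there involves
$h$ only at points of $U'$, and $h^{-1}$ only at points of $h(U')$;
\item \eqref{eq:left} holds on $\overline P\times[-2,-1]$, and \eqref{eq:right} holds
on $\overline P\times[2,3]$.
\end{itemize}
By \eqref{eq:periodic}, the restriction of $h'$ to $P\times(-2,3)$ extends uniquely to
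a map $\tilde h$ on $P\times\R$ which commutes with $\tau$. It descends to a local
homeomorphism
\[ \bar h\co P\times\T\longrightarrow\cR'\times T^*Q_{i+1}. \]
The drift descends too, so $\bar h$ satisfies \eqref{eq:lift}. On
$K\times D_{i+1}(a-1)$, it changes the free coordinates of $Q_{i+1}$ by at most
$3\eta$. It remains to show that $\bar h$ is a symplectic homeomorphism near this set.

\medskip\noindent\emph{Step 4: injectivity.}
Let $x,y\in E(\R)$ satisfy $\tilde h(x)=\tilde h(y)$ and $t(x)\leq t(y)$. Applying a
power of $\tau$, we may assume that $-2\leq t(x)<2$. If $t(y)>3$, then $y=\tau^n(y')$
with $n\geq1$ and $-1<t(y')\leq3$, and \eqref{eq:bounds} gives
\[ t(\tilde h(y))\geq 3-3\eta>2+3\eta\geq t(\tilde h(x)), \]
which is absurd. Thus $x$ and $y$ lie in $E([-2,3])$, where $\tilde h=h'$ is
injective, and $x=y$. Since $\tilde h$ commutes with $\tau$, it follows that $\bar h$
is injective on $K\times D_{i+1}(a-1)$. By Lemma~\ref{lem:injective}, it is a
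homeomorphism from a neighborhood $X_0$ of this set onto an open set.

\medskip\noindent\emph{Step 5: approximation.}
Let $h_j$ be symplectic embeddings which converge uniformly to $h$ on $U'$. Define
$h_j'$ by \eqref{eq:furl}, with $h_j$ in all three places. By Section~\ref{sec:sympeo}
and the choice of $P$, for large $j$ the maps $h'_j$ are symplectic embeddings of
$P\times(-2,3)$, and they converge uniformly to $h'$. The inequalities \eqref{eq:left}
and \eqref{eq:right} are strict and hold on compact sets, so they hold for $h_j$ when
$j$ is large. The cancellations of Step 3 then give the exact identity
$h_j'\tau=\tau h_j'$ on $P\times(-2,-1)$. Hence the $h'_j$ descend to symplectic
immersions $\bar h_j$ of $P\times\T$, which converge uniformly to $\bar h$.

Each point of $P\times(-2,3)$ has a neighborhood on which $t\circ h'$ varies by less
than $1$. For large $j$, the function $t\circ h_j'$ varies by less than $4$ there, so
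$h_j'$ remains injective there after reducing $t$ modulo $4$. By
Lemma~\ref{lem:injective}, the $\bar h_j$ are eventually embeddings on each open set
$X_1\Subset X_0$. Thus $\bar h|_{X_0}$ is a symplectic homeomorphism.
\end{proof}

\subsection{Toral lifts near a point}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $z_0\in\cR$ and set
\[ \eta=\tfrac1{10}3^{-k},\qquad D=[-k-6,k+6]^k,\qquad X=(-k-7,k+7)^k. \]
Take a lift of $f$ near $(z_0,0)$ and precompose it with the cotangent lift of a
linear contraction of $\R^k$. We obtain a lift $\theta$ near $K\times\overline X$, for
some compact neighborhood $K$ of $z_0$. Write $\theta(z,q,0)=(f(z),g_z(q),0)$.

The map $g_{z_0}$ is a homeomorphism from $X$ onto an open set $Y\subset\R^k$.
Theorem~\ref{theo:KS}, applied to its inverse, gives a diffeomorphism
$\gamma\co Y\to X$ with $|\gamma(g_{z_0}(q))-q|<\eta/2$ on $X$. After shrinking $K$,
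we have $g_z(D)\subset Y$ and $|\gamma(g_z(q))-q|\leq\eta$ for all $z\in K$ and
$q\in D$. If $\Gamma\co T^*Y\to T^*X$ is the cotangent lift of $\gamma$, then
$(\Id\times\Gamma)\circ\theta$ is an $\eta$--small lift of $f$ near $K\times D_0(k+6)$.

Now apply Lemma \ref{lem:furl} for $i=0,\dots,k-1$, with the parameters $k+6-i\geq7$
and $3^i\eta\leq\frac1{10}$. The result is a lift of $f$ near $K\times\T^k$.
\end{proof}

\section{Lifting Hamiltonian isotopies}\label{sec:dynamics}

\subsection{Fragmentation and lifts}

Since a reduced homeomorphism of corank $k$ is also reduced of corank $k+6$,
Theorem~\ref{theo:dynamics} is contained in the next statement.

\begin{prop}\label{prop:dynamics}
Let $f$ be reduced of corank $k\geq6$ and let $H\in C_c^\infty([0,1]\times\cR)$. There
is $G\in C^0_{\Ham}(\cR'\times T^*\T^k)$ such that, for all $t$,
\begin{enumerate}
\item $G_t(f(z),q,0)=H_t(z)$ for all $z\in\cR$ and $q\in\T^k$;
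\item $\phi_G^t$ is a toral lift of $f\phi_H^tf^{-1}$ over all of $\cR'$.
\end{enumerate}
\end{prop}

We need Banyaga's fragmentation lemma \cite{Ba} for isotopies, and recall its proof.

\begin{lemma}\label{lem:frag}
Given an open cover of $\cR$ and $H\in C_c^\infty([0,1]\times\cR)$, one can write
$H=H^1\#\cdots\#H^r$, where each $H^l$ is smooth and compactly supported in a member
of the cover.
\end{lemma}

\begin{proof}
Let $S$ be a compact set containing the supports of all the $H_t$. Fix smooth
functions $\rho_1,\dots,\rho_s$, each compactly supported in a member of the cover,
whose sum is $1$ on $S$. For $b,c\in[0,1]$, the isotopy
$t\mapsto\phi_H^{ct}(\phi_H^{bt})^{-1}$ is generated by
$cH_{ct}-bH_{bt}\circ\phi_H^{bt}(\phi_H^{ct})^{-1}$. This function is supported in
$S$, depends smoothly on $(b,c)$, and vanishes for $b=c$. Taking
$(b,c)=(\frac{l-1}n,\frac ln)$ for $l=n,\dots,1$, with $n$ large, we reduce to the case
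where $H$ is supported in $S$ and is as $C^1$--small as we wish.

In that case, put $F^l=(\rho_1+\dots+\rho_l)H$ and
$H^l_t=(\rho_lH_t)\circ\phi^t_{F^{l-1}}$, with $F^0=0$. Then $F^l=F^{l-1}\#H^l$ and
$F^s=H$. The support of $H^l$ lies in a small neighborhood of that of $\rho_l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dynamics}]
If $G$ and $G'$ satisfy (1) and (2) for $H$ and $H'$, then $G\#G'$ satisfies them for
$H\#H'$. By Proposition~\ref{prop:local} and Lemma~\ref{lem:frag}, we may therefore
assume that $H$ is supported in the interior of a compact set $K$ over which $f$ has a
toral lift $\Theta$ of rank $k$. Let $u$ be the drift of $\Theta$.

Choose a compactly supported smooth function $\chi(p)$, equal to $1$ near $0$, such
that $K\times\T^k\times\supp\chi$ lies in the domain of $\Theta$. The flow of
$F_t(z,q,p)=\chi(p)H_t(z)$ preserves $p$ and equals $\phi_H^t\times\Id$ near
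$\{p=0\}$. Let $G=F\circ\Theta^{-1}$, extended by zero. By Section~\ref{sec:sympeo},
it is a continuous Hamiltonian which generates $\Theta\phi_F^t\Theta^{-1}$.

Consider a point $x=(f(z),q',0)$. If $z\in K$, then $x=\Theta(z,q,0)$ for some $q$.
Hence $G_t(x)=H_t(z)$ and
\[ \phi_G^t(x)=\big(f(\phi_H^t(z)),\ q'+u(\phi_H^t(z),q)-u(z,q),\ 0\big). \]
If $z\notin K$, then $x\notin\Theta(K\times\T^k\times\supp\chi)$, because
$\Theta^{-1}$ is a lift of $f^{-1}$. Hence $G_t(x)=0=H_t(z)$, and $x$ and $z$ are
fixed by the respective flows. Finally, the drift in the displayed formula vanishes
for $z$ near $\partial K$, so it extends continuously by zero.
\end{proof}

\subsection{The stable displacement energy}

The displacement energy is computed with the Hofer norm
$\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$ of compactly supported smooth Hamiltonians.

\begin{proof}[Proof of Corollary \ref{cor:energy}]
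We may assume that $k\geq6$. Let $\ell\geq1$, and let $H$ be a Hamiltonian on
$\cR\times T^*\T^\ell$ such that $\phi_H^1$ displaces $A\times\T^\ell$. This manifold
is not compact, so $\min H_t\leq0\leq\max H_t$. Apply Proposition~\ref{prop:dynamics}
to $f\times\Id_{T^*\T^\ell}$ and $H$. We get a continuous Hamiltonian $G$ on
$\cR'\times T^*\T^\ell\times T^*\T^k$ such that $\phi^1_G$ displaces
$A'=f(A)\times\T^{\ell+k}$. The trajectories starting on $A'$ stay in $\{p=0\}$, where
$p$ is the fiber variable of the last factor.

Fix $\eps>0$. By property (1) and uniform continuity, there is $\delta>0$ such that
\[ \min H_t-\eps\leq G_t\leq\max H_t+\eps\quad\text{on }\{|p|\leq\delta\}. \]
Choose a smooth compactly supported approximation $G'$ of $G$ such that $|G'-G|<\eps$,
the map $\phi^1_{G'}$ displaces $A'$, and $\phi_{G'}^t(A')\subset\{|p|<\delta/2\}$ for
all $t$. Let $\chi(p)\in[0,1]$ be a cutoff function which is supported in
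$\{|p|<\delta\}$ and equals $1$ on $\{|p|\leq\delta/2\}$. Then $\phi^1_{\chi G'}$
displaces $A'$, and $\|\chi G'\|\leq\|H\|+4\eps$.

This proves that $e_{\ell+k}(f(A))\leq e_\ell(A)$, so $e_\infty(f(A))\leq e_\infty(A)$.
The same argument applies to $f^{-1}$.
\end{proof}

\section{$C^0$--rigidity of the reduction}\label{sec:rigidity}

We first extend Proposition \ref{prop:local} from points to contractible sets, and
then deduce Theorem~\ref{theo:main} and its corollaries. In this section $d=4m+1$.

\subsection{Toral lifts over contractible sets}

The following lemma is an explicit instance of the flexibility of symplectic
embeddings in high codimension, discovered by Gromov.

\begin{lemma}\label{lem:compress}
Let $K$ be compact and contractible in $\cR$. There are a point $z_0\in\cR$ and a
compactly supported Hamiltonian diffeomorphism $\varphi$ of $\cR\times T^*\R^d$ such
that $\varphi(K\times\{0\})\subset\{z_0\}\times T^*\R^d$.
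\end{lemma}

\begin{proof}
Let $O$ be an open neighborhood of $K$, and $c_s\co O\to\cR$, $s\in[0,1]$, a smooth
homotopy from the inclusion to a constant map $z_0$. Let $\xi\co O\to\R^d$ be an
embedding, given by Whitney's theorem. Write $\omega$ for the symplectic form of $\cR$
and $\Omega=\omega\oplus\sum dy_l\wedge dx_l$ for that of $\cR\times T^*\R^d$. Define
$1$--forms on $O$ by
\[ \beta_s(v)=-\int_0^s\omega\big(\partial_rc_r,\,dc_r(v)\big)\,dr. \]
Let $y_s(z)$ be the linear form on $\R^d$ which satisfies $y_s(z)\circ d\xi_z=\beta_s$
and vanishes on the orthogonal complement of the image of $d\xi_z$. Consider the path
of embeddings $\iota_s\co O\to\cR\times T^*\R^d$ given by
\[
\iota_s(z)=\begin{cases}
\big(z,\ (1+s)\xi(z),\ 0\big), & s\in[-1,0],\\
\big(c_s(z),\ \xi(z),\ y_s(z)\big), & s\in[0,1].
\end{cases}
\]
On each of the two intervals, $\Omega(\partial_s\iota_s,d\iota_s(v))=0$ for all
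$v\in TO$. On the first one this is because $z$ does not move and $y=0$. On the
second, the expression equals $\omega(\partial_sc_s,dc_s(v))+\partial_s\beta_s(v)=0$.

The field of covectors $\Omega(\partial_s\iota_s,\cdot)$ is thus conormal to
$\iota_s(O)$. It is therefore the differential, along $\iota_s(O)$, of a function
which is linear on the fibers of a tubular neighborhood. On each interval, this
function can be chosen to depend smoothly on $s$. Cutting it off away from
$\iota_s(K)$, and adjusting its sign, we get a compactly supported Hamiltonian whose
vector field at $\iota_s(z)$ is $\partial_s\iota_s(z)$ for all $z\in K$. The
composition $\varphi$ of the two resulting Hamiltonian diffeomorphisms satisfies
$\varphi\circ\iota_{-1}=\iota_1$ on $K$.
\end{proof}

\begin{prop}\label{prop:global}
Let $f$ be reduced of corank $k\geq6$, and let $K$ be compact and contractible in
$\cR$. Then $f$ has a toral lift of rank $d+k$ over $K$.
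\end{prop}

\begin{proof}
Take $z_0$ and $\varphi$ from Lemma~\ref{lem:compress}. By
Proposition~\ref{prop:local}, $f$ has a toral lift $\Theta_0$ of rank $k$ over a
compact neighborhood $K_0$ of $z_0$. Choose a closed ball $B\subset T^*\R^d$, centered
at $0$, such that $\varphi(K\times B)\subset K_0\times T^*\R^d$.

The homeomorphism $\hat f=f\times\Id_{T^*\R^d}$ is reduced of corank $k$. Up to the
order of the factors, $\Theta_0\times\Id_{T^*\R^d}$ is a toral lift of $\hat f$ over
$K_0\times T^*\R^d$. Proposition~\ref{prop:dynamics}, applied to $\hat f$, provides an
everywhere defined toral lift $\Psi$ of $\hat f\varphi\hat f^{-1}$. The composition
\[ \Theta=\Psi^{-1}\circ(\Theta_0\times\Id_{T^*\R^d})\circ(\varphi\times\Id_{T^*\T^k}) \]
is defined near $K\times B\times\T^k$, and it is a lift of
\[ (\hat f\varphi^{-1}\hat f^{-1})\circ\hat f\circ\varphi=\hat f. \]
In other words, for $(z,b)$ near $K\times B$,
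\[ \Theta(z,b,q,0)=\big(f(z),\,b,\,q+u(z,b,q),\,0\big). \]

Let $L$ be a Lagrangian torus in the interior of $B$, for instance a product of small
circles. Identify a neighborhood $V$ of $L$ symplectically with a neighborhood of the
zero section in $T^*\T^d$. By the last formula, $\Theta$ maps a neighborhood of
$K\times L\times\T^k$ into $\cR'\times V\times T^*\T^k$. Under our identification, its
restriction to this neighborhood is a lift of $f$ near $K\times\T^{d+k}$, with drift
$(0,u)$.
\end{proof}

\subsection{Proofs of the main results}

We conclude with the covering argument of \cite[Section 2]{Op22}.

\begin{proof}[Proof of Theorem \ref{theo:main}]
The map $f$ is reduced of corank $k+6$, and $N=d+k+6$. By
Proposition~\ref{prop:global}, it has a toral lift $\Theta$ of rank $N$ over $K$.
Choose a relatively compact open neighborhood $O$ of $K$ such that
$\overline O\times\T^N$ lies in the domain of $\Theta$.

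Fix $j\geq1$. For $\delta>0$ small enough, the set
$X=O\times\T^N\times\{|p|<\delta\}$ is relatively compact in the domain of $\Theta$,
and $\dist(\pr\,\Theta(z,q,p),f(z))<1/j$ on $X$. The $\T^N$--component of $\Theta|_X$
is homotopic to $(z,q,p)\mapsto q$: first contract $p$ to $0$, then contract the drift
to $0$. Let $\Theta'$ be a smooth symplectic embedding of $X$, so close to $\Theta$
that its $\T^N$--component is in the same homotopy class and
\begin{equation}\label{eq:close}
\dist\big(\pr\,\Theta'(z,q,p),f(z)\big)<2/j\quad\text{on }X.
\end{equation}
The $\T^N$--component of $\Theta'$ can then be written $q+v(z,q,p)$, where
$v\co X\to\R^N$ is smooth. The same formula, with $q\in\R^N$, defines a symplectic
immersion
\[ \widetilde\Theta\co O\times\R^N\times\{|p|<\delta\}\longrightarrow\cR'\times T^*\R^N \]
which covers $\Theta'$ and commutes with the translations of $q$ by $4\Z^N$. It is
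injective. Indeed, two points with the same image differ by such a translation, since
$\Theta'$ is injective, and the translation is trivial, since it commutes with
$\widetilde\Theta$.

For $\lambda$ large enough, the symplectic map $(q,p)\mapsto(\lambda q,p/\lambda)$
sends $B^{2N}(j)$ into $\R^N\times\{|p|<\delta\}$. We set
$\Phi_j(z,q,p)=\widetilde\Theta(z,\lambda q,p/\lambda)$. This is a symplectic
embedding of $O\times B^{2N}(j)$, and the required convergence follows from
\eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
Let $\ell\geq0$ and $0<a<w(W\times\R^{2\ell})$. Then $W\times\R^{2\ell}$ contains a
closed symplectic ball $K$ of capacity $a$, lying in a slightly larger open one. In
particular, $K$ is contractible in $W\times\R^{2\ell}$. Apply Theorem~\ref{theo:main}
to the reduced homeomorphism
\[ f\times\Id\co W\times\R^{2\ell}\longrightarrow f(W)\times\R^{2\ell}, \]
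and let $N'$ be the corresponding integer. For $j\geq a$, the product
$K\times B^{2N'}(j)$ contains a symplectic ball of capacity $a$, which $\Phi_j$ embeds
in $f(W)\times\R^{2\ell+2N'}$. Hence $w_\infty(f(W))\geq a$. It follows that
$w_\infty(f(W))\geq w_\infty(W)$, and $f^{-1}$ gives the opposite inequality.

Suppose now that the inclusion of $W$ in $\cR$ is null-homotopic. A relatively compact
subset of $W\times\R^{2N}$ lies in $K\times B^{2N}(j)$ for some compact set
$K\subset W$ and all large $j$. The set $K$ is contractible in $\cR$, so
Theorem~\ref{theo:main} applies to $f$ and $K$. Since $f(K)$ is a compact subset of the
open set $f(W)$, we have $\Phi_j(K\times B^{2N}(j))\subset f(W)\times\R^{2N}$ for large
$j$. The inclusion of $f(W)$ in $\cR'$ is also null-homotopic, so the same argument
applies to $f^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonsqueezing}]
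By Corollary \ref{cor:width} and Gromov's theorem,
\[ a=w_\infty(B)=w_\infty(f(B))\leq w_\infty(Z^{2m}(A))=A. \qedhere \]
\end{proof}

\end{document}
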